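\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rema}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title[The Osgood threshold for $L^\infty$ ill-posedness]{The Osgood threshold for $L^\infty$ ill-posedness of transport equations with singular integral forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Elgindi and Masmoudi showed that $\partial_tf+u\cdot\nabla f=Rf$ is ill-posed in $L^\infty$ when $u$ is Lipschitz and divergence-free and $R$ is a suitable singular integral. We determine exactly which moduli of continuity can replace the Lipschitz one. If $u$ has an Osgood modulus, or has bounded variation, and $R$ is not a multiple of the identity, then generic continuous data give solutions which are unbounded on every open subset of space-time. Conversely, for every concave non-Osgood modulus $\mu$ there is one divergence-free field in $L^1_tC^\mu_x$ for which all data in $L^2\cap L^\infty$ have bounded solutions, whatever $R$ is. We also prove that the 2d Euler equations forced by any non-scalar $R$ have no Yudovich solution for generic continuous vorticity.
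\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Ill-posedness in $L^\infty$}
A Cauchy problem can fail to be well-posed in a given space in several ways. Small data may produce solutions of size one in a short time (mild ill-posedness), or arbitrarily large solutions (strong ill-posedness), or there may be no solution in the space at all. This paper is about the last possibility for the equation
\begin{equation}\label{lin}
\partial_tf+u\cdot\nabla f=Rf,\qquad \operatorname{div}u=0,\qquad f(0)=f_0,
\end{equation}
on $(0,T)\times\R^n$, $n\ge2$. This equation isolates a feature of many incompressible models. Transport preserves the $L^\infty$ norm, while the pressure or the Biot--Savart law brings in an operator which is unbounded on $L^\infty$.

Throughout, a \emph{singular integral} is an operator
$$Rf=\lambda f+\mathrm{p.v.}\,K*f,$$
where $\lambda\in\R$ and $K$ is real, smooth away from $0$, homogeneous of degree $-n$ and of mean zero on the unit sphere. We call $R$ \emph{non-scalar} if $K\not\equiv0$. We write $\|f\|_*=\max(\|f\|_{L^2},\|f\|_{L^\infty})$.

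\begin{defn}
Let $u\in L^1(0,T;L^\infty)$. A \emph{weak solution} of \eqref{lin} on $[0,\delta]$ is a distributional solution $f\in L^\infty(0,\delta;L^2)$ which is weakly continuous in time and equals $f_0$ at $t=0$. It is a \emph{bounded solution} if also $f\in L^\infty((0,\delta)\times\R^n)$.
\end{defn}

\subsection{Previous ill-posedness results}
The main result of Elgindi and Masmoudi \cite{EM} is that \eqref{lin} is strongly ill-posed in $L^\infty$ if $u\in L^\infty_t\mathrm{Lip}$ and if $R$ produces a logarithmic singularity in a quantitative sense (Assumption 1 there). Their method also gives the ill-posedness of the Euler equations in $C^k$, which Bourgain and Li \cite{BL} obtained independently. It rests on an estimate for the commutator of $R$ with the flow of $u$, and this requires a bi-Lipschitz flow. In Section 5 of \cite{EM}, doing without the Lipschitz bound is singled out as a challenge, because a bounded vorticity only generates a log-Lipschitz velocity.

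A rough velocity can change the behavior of \eqref{lin}. Elgindi \cite{E1} gave a bounded incompressible field for which the $L^p$ norms grow much faster in $p$ than they can for Lipschitz fields. We ask the opposite question: how rough must $u$ be in order to keep solutions bounded?

\subsection{The general results of the paper}
A \emph{modulus} is a continuous, increasing, concave function $\mu:[0,\infty)\to[0,\infty)$ with $\mu(0)=0$. We set
$$\|v\|_{C^\mu}=\|v\|_{L^\infty}+\sup_{x\ne y}\frac{|v(x)-v(y)|}{\mu(|x-y|)},$$
and we call $\mu$ \emph{Osgood} if $\int_0^1dr/\mu(r)=\infty$. The log-Lipschitz modulus $r\log(e+1/r)$ is an example. We consider divergence-free fields in either of the following classes:
\begin{itemize}
\item[(O)] $u\in L^1(0,T;C^\mu)$ for some Osgood modulus $\mu$;
\item[(BV)] $u\in L^1(0,T;BV\cap L^\infty)$.
\end{itemize}
In both cases $u$ has a measure preserving flow, and solving \eqref{lin} along it gives a weak solution for each $f_0\in L^2$. We call it the \emph{Lagrangian solution}. In case (O) it is the only weak solution, and in both cases any bounded solution coincides with it (Lemma \ref{lagr}).

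\begin{thm}\label{main}
Let $R$ be any non-scalar singular integral and let $u$ satisfy {\rm(O)} or {\rm(BV)}. For all $f_0$ in a dense $G_\delta$ subset of $L^2\cap C_0(\R^n)$, the Lagrangian solution of \eqref{lin} is essentially unbounded on every non-empty open subset of $(0,T)\times\R^n$. In particular, for these data \eqref{lin} has no bounded solution on any interval $[0,\delta]$.
\end{thm}

The Osgood condition cannot be weakened.

\begin{thm}\label{sharp}
Let $\mu$ be a modulus which is not Osgood. There is a divergence-free $u\in L^1(0,T;C^\mu)$ such that, for every singular integral $R$ and every $f_0\in L^2\cap L^\infty$, equation \eqref{lin} has a weak solution on $[0,T]$ which depends linearly on $f_0$ and satisfies
$$\operatorname*{ess\,sup}_{0<t<T}\|f(t)\|_*\le C\|f_0\|_*,$$
with $C$ independent of $f_0$. If $\mu(r)=r^\alpha$, $0<\alpha<1$, one can take $u\in L^\infty(0,T;C^\alpha)$.
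\end{thm}

\begin{cor}
Fix a modulus $\mu$ and a non-scalar $R$. Then $\mu$ is Osgood if and only if, for every divergence-free $u\in L^1(0,T;C^\mu)$, some $f_0\in L^2\cap L^\infty$ has no bounded solution on any interval $[0,\delta]$.
\end{cor}

\begin{rema}
Theorem \ref{main} contains norm inflation for smooth data. Indeed, a bound on $\|f\|_{L^\infty((0,\delta)\times\R^n)}$ for all $f_0\in C_c^\infty$ with $\|f_0\|_*\le\epsilon$ would extend to $L^2\cap C_0$ by linearity and density. Theorem \ref{sharp} makes no claim of uniqueness; its proof uses the non-uniqueness of transport by $u$.
\end{rema}

\subsection{How the Osgood condition arises}
An operator which is bounded on $L^\infty$ has a kernel of finite total variation. We show that, after a suitable modification, a bounded solution operator must have a kernel which charges the diagonal. The forcing $R$ then feeds each shell $|x-y|\approx r$ at a rate independent of $r$. The flow can only alter the content of that shell at the relative rate $\mu(r)/r$, so the shell carries mass at least of order $r/\mu(r)$. The sum of these masses over dyadic $r$ diverges exactly when $\mu$ is Osgood. No commutator estimate is needed.

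When the sum converges, a flow can instead shrink whole segments to points in finite time. We use this to erase the small scales of $f_0$ before $R$ has time to act on them.

\subsection{Application to perturbations of the Euler equations}
The non-linear problem behind \eqref{lin} is
\begin{equation}\label{euler}
\partial_t\omega+u\cdot\nabla\omega=R\omega,\qquad u=\nabla^\perp\Delta^{-1}\omega,\qquad x\in\R^2 .
\end{equation}
By a \emph{Yudovich solution} on $[0,\delta]$ we mean a weak solution in $L^\infty(0,\delta;L^p\cap L^\infty)$ for some $p<2$. Let $\mathcal Y$ be the space of continuous functions supported in the closed unit disc, with the $L^\infty$ norm.

\begin{thm}\label{nonlin}
Let $R$ be any non-scalar singular integral on $\R^2$. For all $\omega_0$ in a dense $G_\delta$ subset of $\mathcal Y$, equation \eqref{euler} has no Yudovich solution on any interval $[0,\delta]$.
\end{thm}

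For scalar $R$, Yudovich's theorem \cite{Y} gives global solutions after a rescaling of time and amplitude, so the classification is complete. For instance, $\partial_tu+u\cdot\nabla u+\nabla p=Au$, with $A$ a constant matrix, is solvable in the Yudovich class for all $\omega_0\in\mathcal Y$ if and only if $Au=\lambda u+\lambda'u^\perp$ for some constants $\lambda,\lambda'$.

\subsection{Comparison with some recent results}
Mild ill-posedness of \eqref{euler} was proved in \cite{EM}, and strong ill-posedness was conjectured there. Elgindi and Shikh Khalil \cite{ES} proved norm inflation near zero for second order Riesz transforms, and remarked that their strategy can be used for general Riesz transforms. Theorem \ref{nonlin} gives non-existence, for generic data and for every $R$. The limit system in its proof is, for second order Riesz transforms, a Lagrangian form of their model. We also use the expansion of the velocity due to Kiselev and \v Sver\'ak \cite{KS} and Elgindi \cite{E2}, and we argue by contradiction on a short time scale as in Elgindi and Jeong \cite{EJ}. For Baire category arguments in loss of regularity, see \cite{GG}.

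The Osgood condition was recently shown to be sharp for uniqueness in the continuity equation with divergence-free fields by Colombo and Kumar \cite{CK}, and for anomalous dissipation by Liss, Luan and Tan \cite{LLT}. Those constructions concern particular data, while Theorem \ref{sharp} needs one field which acts on all data. Our building block is a version of the Peano snake of Alberti, Crippa and Mazzucato \cite{ACM}. Non-uniqueness through mixing at a singular time goes back to Aizenman \cite{Ai} and Depauw \cite{De}. Treating arbitrary data from fine scales to coarse ones is an idea of Hess-Childs and Rowan \cite{HR}.

\subsection{Outline of the paper}
Section 2 contains the proposition on which Theorem \ref{main} rests, and Section 3 proves that theorem. Theorem \ref{sharp} is proved in Section 4 and Theorem \ref{nonlin} in Section 5.

\section{The building block: mass on the diagonal}

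\subsection{Preliminaries and notation}
We use the bilinear pairing $\la f,g\ra=\int fg$ and write $A^*$ for the transpose of $A$. The Fourier transform is normalized by $\psi(z)=\int\hat\psi(\xi)e^{i\xi\cdot z}d\xi$. The symbol $m$ of $R$ is homogeneous of degree zero and smooth away from $0$, and $R^*$ has symbol $m(-\xi)$. The operator $R$ is bounded on $L^p$ for $1<p<\infty$ and on $L^2\cap C^\gamma$ for $0<\gamma<1$.

Let $\Phi_t$ be the flow of $u$. In case (O) it is the classical flow of homeomorphisms, and in case (BV) it is Ambrosio's regular Lagrangian flow \cite{Am}. In both cases $\Phi_t$ preserves Lebesgue measure, is invertible up to null sets, and satisfies
\begin{equation}\label{speed}
|\Phi_t(x)-\Phi_s(x)|\le\int_s^t\|u(\tau)\|_{L^\infty}d\tau .
\end{equation}
We use three further known results.
\begin{itemize}
\item[(F1)] In case (O), solutions of $\partial_tg+\operatorname{div}(ug)=0$ in $L^\infty_tL^1_x$ are determined by their initial data (Ambrosio and Bernard \cite{AB}).
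\item[(F2)] In case (BV), if $g$ is bounded and $\partial_tg+u\cdot\nabla g=F\in L^1_{loc}$, then $\partial_tg^2+u\cdot\nabla g^2=2gF$ (Ambrosio \cite{Am}).
\item[(F3)] In case (BV), the flow at any fixed time is differentiable in measure (Bianchini and De Nitti \cite{BD}). For a map $\Psi$ this means that there is a measurable matrix field $J$ with $r^{-1}(\Psi(x+rz)-\Psi(x))\to J(x)z$ as $r\to0$, locally in measure in $(x,z)$.
\end{itemize}

\subsection{The equation along the flow}
Let $U_tg=g\circ\Phi_t$ and $R_t=U_tRU_t^{-1}$. By \eqref{speed}, these operators are strongly continuous in $t$ on $L^p$, $1<p<\infty$. They are also uniformly bounded. Hence
$$\dot G_t=R_tG_t,\qquad G_0=\mathrm{Id},$$
defines real invertible operators on these spaces, Lipschitz in $t$ for the operator norm. The Lagrangian solution is $f(t)=U_t^{-1}G_tf_0\in C([0,T];L^2)$.

\begin{lemm}\label{lagr}
In case {\rm(O)} every weak solution is Lagrangian. In case {\rm(BV)} every bounded solution is Lagrangian.
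\end{lemm}

\begin{proof}
Put $F=Rf$. It suffices to show that
\begin{equation}\label{duhamel}
f(t)\circ\Phi_t=f_0+\int_0^tF(s)\circ\Phi_s\,ds .
\end{equation}
In case (O), let $w$ be the difference between $f$ and the solution defined by this formula. Let $\chi\in C_c^\infty$ equal $1$ on $\{|x|\le\rho\}$. Then $\chi w\in L^\infty_tL^1_x$ solves the transport equation with zero data and source $w\,u\cdot\nabla\chi\in L^1_{t,x}$. By (F1) it is obtained by integrating this source along the flow, so it vanishes for $|x|<\rho-\|u\|_{L^1L^\infty}$. Letting $\rho\to\infty$ gives $w=0$.

In case (BV), let $\phi\in C_c^\infty$. The function $g=\phi\circ\Phi_t^{-1}$ is a bounded, compactly supported solution of the free transport equation, continuous in $L^2$. Applying (F2) to $f\pm g$ gives $\frac d{dt}\la f,g\ra=\la F,g\ra$, which is \eqref{duhamel}.
\end{proof}

\subsection{The main proposition}
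Let $I_0\subset(0,T)$ be an open interval and $B_0$ an open ball. We shall refute the estimate
\begin{equation}\label{false}
\|f\|_{L^\infty(I_0\times B_0)}\le M\|f_0\|_*\qquad\text{for all }f_0\in L^2\cap C_0,
\end{equation}
where $f$ is the Lagrangian solution. Write $\mathcal D=\{(x,y):x=y\}$.

\begin{prop}\label{atom}
Suppose that \eqref{false} holds. Then there are a compact interval $I$ of positive length, a compact set $B$ of positive measure, constants $c,C>0$ and a bounded operator $V$ on $L^2$ such that $P_t=G_tV$ has the following property. For each $t\in I$ there is a real measure $\nu_t$ on $B\times B$ with
\begin{equation}\label{kernel}
\la P_th,\phi\ra=\int\phi(x)h(y)\,d\nu_t(x,y)
\end{equation}
for all bounded Borel $h,\phi$ vanishing outside $B$, and
\begin{equation}\label{mass}
|\nu_t|(B\times B)\le C,\qquad \nu_t(\mathcal D)\ge c .
\end{equation}
\end{prop}

\begin{proof}
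Fix $t_0\in I_0$. Let $B$ be a compact set of positive measure which $\Phi_{t_0}$ maps into the ball concentric with $B_0$ and of half its radius. By \eqref{speed}, continuity in $L^2$ and mollification of the data, there is an interval $I$ around $t_0$ such that
\begin{equation}\label{bound}
\|G_tg\|_{L^\infty(B)}\le M\|g\|_*\qquad(t\in I,\ g\in L^2\cap L^\infty).
\end{equation}
Write $G=G_{t_0}$. The choice $V=G^*$ would make $P_{t_0}$ positive, but $G^*$ need not be bounded on $L^\infty$. We therefore truncate it.

\smallskip\noindent\emph{Step 1: A majorant for $G^*$.}
Let $\mathcal P_k$ be the partition of $B$ by dyadic cubes of side $2^{-k}$. The functions $\rho_k=\sum_{A\in\mathcal P_k}|G^*1_A|$ increase to a limit $\rho$. For $g\ge0$, applying \eqref{bound} to $g\operatorname{sgn}(G^*1_A)$ gives $\int g|G^*1_A|\le M|A|\,\|g\|_*$. Thus $\int g\rho\le M|B|\,\|g\|_*$. Taking for $g$ the indicators of sets of measure at most one, we obtain
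$$|\{\rho>\Lambda\}|\le M|B|/\Lambda\qquad\text{for }\Lambda>M|B| .$$
Moreover $|G^*h|\le\rho$ a.e. whenever $|h|\le1_B$, because the averages of $h$ on $\mathcal P_k$ converge to $h$ in $L^2$.

\smallskip\noindent\emph{Step 2: The choice of $V$.}
Let $E=\{\rho\le\Lambda\}$ and $V=1_EG^*$. If $|h|=1_B$, then $\|G^*h\|_{L^2}^2\ge4c$ and $\|G^*h\|_{L^4}\le C$, with $c,C>0$ independent of $h$. For $\Lambda$ large, H\"older's inequality gives
$$\la P_{t_0}h,\bar h\ra=\int_E|G^*h|^2\ge4c-C^2|\{\rho>\Lambda\}|^{1/2}\ge2c .$$
Fix such a $\Lambda$. After shrinking $I$ we have
\begin{equation}\label{pos}
\operatorname{Re}\la P_th,\bar h\ra\ge c\qquad(t\in I,\ |h|=1_B).
\end{equation}
By Step 1 and \eqref{bound}, we also have $\|P_th\|_{L^\infty(B)}\le C$ whenever $|h|\le1_B$.

\smallskip\noindent\emph{Step 3: The kernel.}
The last bound gives $\sum_{A,A'\in\mathcal P_k}|\la P_t1_{A'},1_A\ra|\le C|B|$. Place the mass $\la P_t1_{A'},1_A\ra$ at a point of $A\times A'$, and let $\nu_t$ be a weak-$*$ limit of these measures as $k\to\infty$. Then \eqref{kernel} holds for $h,\phi\in C(B)$. Both sides are continuous under bounded pointwise convergence, so it holds for bounded Borel functions.

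Finally, \eqref{pos} with $h=1_Be^{i\xi\cdot x}$ reads $\int\cos(\xi\cdot(y-x))\,d\nu_t\ge c$. Averaging in $\xi$ against a Gaussian gives $\int e^{-|x-y|^2/r^2}d\nu_t\ge c$ for all $r>0$. Letting $r\to0$ gives $\nu_t(\mathcal D)\ge c$.
\end{proof}

\section{Proof of the linear Theorem \ref{main}}

For fixed $I_0$, $B_0$ and $j$, the set of $f_0\in L^2\cap C_0$ with $\|f\|_{L^\infty(I_0\times B_0)}\le j$ is closed, convex and symmetric. If it has an interior point, then \eqref{false} holds for some $M$. Countably many cylinders $I_0\times B_0$ form a basis of open sets. By Baire's theorem and Lemma \ref{lagr}, it therefore suffices to derive a contradiction from the conclusion of Proposition \ref{atom}. Note that $\dot P_t=R_tP_t$.

\subsection{Osgood fields}
We test $P_t$ on plane waves carried by the flow. Set
$$e^t_\xi=1_Be^{i\xi\cdot\Phi_t},\qquad z_t(x,y)=\Phi_t(y)-\Phi_t(x),\qquad
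w(t,\xi)=\la P_te^t_\xi,e^t_{-\xi}\ra=\int e^{i\xi\cdot z_t}d\nu_t .$$
The map $t\mapsto e_\xi^t$ is absolutely continuous in $L^2$. Differentiating the pairing and using \eqref{kernel}, we get
\begin{equation}\label{symbol}
\partial_tw=m(\xi)w+\int i\xi\cdot\dot z_t\,e^{i\xi\cdot z_t}d\nu_t+\mathcal E(t,\xi),
\end{equation}
where $\mathcal E=\la P_te^t_\xi,(R_t^*-m(\xi))e^t_{-\xi}\ra$. Each term is a sum of $L^2$ pairings and so is measurable in $(t,\xi)$. Since $U_t^{-1}e^t_{-\xi}=1_{\Phi_t(B)}e^{-i\xi\cdot x}$, Plancherel's theorem gives
$$|\mathcal E(t,\xi)|^2\le C\int|m(\xi-\eta)-m(\xi)|^2\,|\widehat{1_{\Phi_t(B)}}(\eta)|^2d\eta .$$
Thus $\mathcal E$ is bounded, and for each $t$ it tends to zero as $|\xi|\to\infty$.

As $K\not\equiv0$, there is a real $\psi\in C_c^\infty(\{1<|z|<2\})$ with $R\psi(0)=1$. The function $R\psi$ is continuous and vanishes at infinity. Evaluate \eqref{symbol} at $\xi/r$, multiply by $\hat\psi(\xi)$, and integrate over $\xi\in\R^n$ and $t\in I=[t_1,t_2]$. As $r\to0$ we find
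\begin{equation}\label{balance}
\Big[\int\psi(z_t/r)\,d\nu_t\Big]_{t_1}^{t_2}=\int_I\int(R\psi)(z_t/r)\,d\nu_t\,dt+\int_IT_r(t)\,dt+o(1),
\end{equation}
where
$$T_r(t)=\frac1r\int\dot z_t\cdot(\nabla\psi)(z_t/r)\,d\nu_t .$$
Now $z_t$ vanishes exactly on $\mathcal D$. By dominated convergence, the left side of \eqref{balance} tends to $0$, and the first term on the right tends to $\int_I\nu_t(\mathcal D)\,dt\ge c|I|$. Hence
\begin{equation}\label{flux}
\int_I|T_r(t)|\,dt\ge\tfrac12c|I|\qquad\text{for all small }r .
\end{equation}
On the other hand, $|\dot z_t|\le\|u(t)\|_{C^\mu}\,\mu(|z_t|)$ and $\mu(2r)\le2\mu(r)$, so
$$\frac r{\mu(r)}|T_r(t)|\le C\|u(t)\|_{C^\mu}\,|\nu_t|(\{r<|z_t|<2r\}).$$
For $r=2^{-j}$ the sets on the right are disjoint. Summing in $j$ and using \eqref{mass} and \eqref{flux}, we obtain
$$\int_0^{2^{-j_0}}\frac{dr}{\mu(r)}\le\sum_{j>j_0}\frac{2^{-j}}{\mu(2^{-j})}\le C\int_I\|u(t)\|_{C^\mu}dt<\infty$$
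for $j_0$ large. This contradicts the Osgood condition. \qed

\subsection{Fields of bounded variation}
Here we use fixed plane waves $e_\xi=1_Be^{i\xi\cdot x}$, and identify $R_t^*$ at high frequency.

\begin{lemm}\label{freeze}
For each $t$ there is a Borel field of invertible matrices $L_t(x)$ such that, for all $\zeta\in C(B)$ and $\xi\ne0$,
$$\big\|R_t^*(\zeta e_{-\xi/r})-m(L_t\xi)\,\zeta e_{-\xi/r}\big\|_{L^2}\to0\qquad\text{as }r\to0 .$$
\end{lemm}

Assume the lemma for the moment. For $\zeta\in C(B)$ and $\psi\in C_c^\infty(\R^n\setminus\{0\})$, let
$$F_r(t)=\int\hat\psi(\xi)\la P_te_{\xi/r},\zeta e_{-\xi/r}\ra\,d\xi=\int\zeta(x)\,\psi\Big(\frac{y-x}r\Big)d\nu_t .$$
Then $F_r(t)\to0$ for each $t\in I$, and $F_r'$ is bounded uniformly in $r$ and $t$. By the lemma and \eqref{kernel}, for each $t$,
$$F_r'(t)=\int\zeta(x)\Big(\int\hat\psi(\xi)\,m(L_t(x)\xi)\,e^{i\xi\cdot(y-x)/r}d\xi\Big)d\nu_t+o(1).$$
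Let $\alpha_t$ be the restriction of $\nu_t$ to $\mathcal D$, viewed as a measure on $B$. The Riemann--Lebesgue lemma shows that $F_r'(t)\to\int\zeta\,\Theta_{\psi,t}\,d\alpha_t$, where
$$\Theta_{\psi,t}(x)=\int\hat\psi(\xi)\,m(L_t(x)\xi)\,d\xi=\int K(-z)\,\psi(L_t(x)^Tz)\,dz .$$
This limit has integral zero over every subinterval of $I$, so it vanishes for a.e. $t$. Choose one $t$ for which it vanishes for countable dense families of $\zeta$ and $\psi$. Since $\alpha_t\ne0$ by \eqref{mass}, there is a point $x$ at which $\Theta_{\psi,t}(x)=0$ for all these $\psi$. As $L_t(x)$ is invertible, $K\equiv0$. This is the desired contradiction. \qed

\begin{proof}[Proof of Lemma \ref{freeze}]
The map $\Psi=\Phi_t^{-1}$ is the flow at time $t$ of the field $(s,x)\mapsto-u(t-s,x)$. By (F3) it has a differential in measure $J$. Along a subsequence, for a.e. $x$, the measure preserving maps $z\mapsto r^{-1}(\Psi(x+rz)-\Psi(x))$ converge a.e. to $J(x)z$. By Fatou's lemma, every open neighborhood of the image of the unit ball under $J(x)$ has at least the volume of that ball. Hence $J$ is invertible a.e.

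Let $p=J^T\xi$, which is non-zero a.e., and let
$$h_r=(\zeta e_{-\xi/r})\circ\Psi=b\,e^{-i\xi\cdot\Psi/r},\qquad b=(\zeta1_B)\circ\Psi .$$
The function $b$ is bounded and has bounded support. By (F3) and the continuity of translations, $h_r(x-rz)-e^{ip(x)\cdot z}h_r(x)\to0$ locally in measure in $(x,z)$. Integrating against a Schwartz kernel in $z$ gives
\begin{equation}\label{wkb}
\|a(-ir\nabla)h_r-a(-p)h_r\|_{L^2}\to0\qquad\text{for all }a\in C_c^\infty(\R^n).
\end{equation}
Take $\chi\in C_c^\infty(\R^n\setminus\{0\})$ and apply \eqref{wkb} with $a(\eta)=m(-\eta)\chi(\eta)$ and with $a=\chi$. Since $m$ is bounded and homogeneous of degree zero,
$$\limsup_{r\to0}\|R^*h_r-m(p)h_r\|_{L^2}\le2\|m\|_{L^\infty}\|(1-\chi(-p))\,b\|_{L^2}.$$
The right side tends to zero as $\chi\uparrow1$ on $\R^n\setminus\{0\}$. Composing with $\Phi_t$ proves the lemma with $L_t=J^T\circ\Phi_t$, modified on a null set.
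\end{proof}

\section{Bounded solutions beyond the Osgood condition}

The proof of Theorem \ref{sharp} uses a flow which shrinks every vertical segment of a rectangle to a point.

\begin{lemm}\label{snake}
There are $\kappa\in(0,\frac1{16})$ and a smooth divergence-free field $v$ on $[0,\infty)\times\R^2$, $2\Z^2$-periodic in space and vanishing for $s$ near $0$, such that
\begin{equation}\label{vbounds}
\|v(s)\|_{L^\infty}\le C5^{-s},\qquad\|\nabla v(s)\|_{L^\infty}\le C,
\end{equation}
and whose flow converges uniformly, as $s\to\infty$, to a map which is constant on each vertical segment of $\Sigma=[0,1]\times[-\kappa,\kappa]$.
\end{lemm}

We first deduce the theorem and then prove the lemma.

\subsection{Proof of Theorem \ref{sharp}}
Since $\mu$ is not Osgood, we can choose scales $\ell_k>0$, $k\ge1$, with $\ell_1\le1/5$, $\ell_{k+1}\le\ell_k/5$ and
\begin{equation}\label{scales}
\sum_k\int_0^{\ell_k}\frac{dr}{\mu(r)}<\infty .
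\end{equation}
Fix $\epsilon\in(0,1)$. When $\mu(r)=r^\alpha$, take $\ell_k=5^{-k}$ and $\epsilon=1-\alpha$.

\smallskip\noindent\emph{Step 1: Decomposition of the data.}
Choose a finite, smooth, $2\Z^2$-periodic partition of unity $(\chi_a)$ on $\R^2$, with $\chi_a$ supported in the interior of $c_a+\Sigma+2\Z^2$ for some $c_a\in\R^2$. For each $l\in\{1,\dots,n\}$ fix an index $l'\ne l$. Let $b=(l,a)$ run over all pairs, and let $N_0$ be their number. Put
$$\chi_{k,b}(x)=\chi_a\Big(\frac{(x_{l'},x_l)}{\ell_k}-c_a\Big),\qquad
v_{k,b}(s,x)=\ell_k\,v\Big(s,\frac{(x_{l'},x_l)}{\ell_k}-c_a\Big),$$
where the two components of $v_{k,b}$ point in the directions $x_{l'}$ and $x_l$. Let $Z^{k,b}_s$ be the flow of $v_{k,b}$ and $\pi_{k,b}$ its limit as $s\to\infty$. By \eqref{vbounds}, $|Z_s^{k,b}(x)-x|\le C\ell_k$. Also $Z^{k,b}_s$ and its inverse have Lipschitz constant at most $5^{C_0s}$, for some $C_0\ge1$.

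Let $\varrho_k$ be a standard mollifier on $\R$ at scale $\ell_k$, and let $S_k$ be convolution with $\varrho_k^{\otimes n}$. Let $\sigma_k$ be the compactly supported primitive of $\varrho_{k+1}-\varrho_k$, so that $\|\sigma_k\|_{L^1}\le C\ell_k$. Define
$$g_{k,l}=\big(\varrho_{k+1}^{\otimes(l-1)}\otimes\sigma_k\otimes\varrho_k^{\otimes(n-l)}\big)*f_0,\qquad
h_{k,b}=\partial_l(\chi_{k,b}\,g_{k,l}).$$
The sum over $l$ telescopes, so $\sum_bh_{k,b}=S_{k+1}f_0-S_kf_0$. Young's inequality gives
\begin{equation}\label{hbounds}
\|g_{k,l}\|_*\le C\ell_k\|f_0\|_*,\qquad\|h_{k,b}\|_*+\ell_{k+1}\|\nabla h_{k,b}\|_{L^\infty}\le C\|f_0\|_* .
\end{equation}
The support of $h_{k,b}$ is covered by disjoint segments in the direction $x_l$. On each of them $h_{k,b}$ has integral zero and $\pi_{k,b}$ is constant. Therefore
\begin{equation}\label{invisible}
\la h_{k,b},\phi\circ\pi_{k,b}\ra=0\qquad\text{for all }\phi\in C_c^\infty(\R^n).
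\end{equation}

\smallskip\noindent\emph{Step 2: The velocity field.}
Let $d_k=\ell_{k+1}^\epsilon$ and $t_k=2N_0\sum_{j\ge k}d_j$. Divide $I_k=[t_{k+1},t_k]$ into $N_0$ intervals of length $2d_k$, one for each $b$, with midpoints $t_{k,b}$. On the interval with midpoint $t_{k,b}$, define $s(t)\in[0,\infty]$ by
$$|t-t_{k,b}|=d_k5^{-\epsilon s(t)},$$
and set $u(t)=s'(t)\,v_{k,b}(s(t))$ and $\Phi_t=Z^{k,b}_{s(t)}$. Thus $\Phi_t$ runs from the identity to $\pi_{k,b}$ and back. For $t\ge t_1$ let $u=0$ and $\Phi_t=\mathrm{Id}$. The field $u$ depends on neither $R$ nor $f_0$.

Both $\mu(r)$ and $r/\mu(r)$ are non-decreasing. Hence a field of size $O(r)$ with gradient $O(1)$, where $r\le1$, has $C^\mu$ norm $O(r/\mu(r))$. By \eqref{vbounds},
$$\int_{I_k}\|u(t)\|_{C^\mu}dt\le C\int_0^\infty\frac{\ell_k5^{-s}}{\mu(\ell_k5^{-s})}\,ds\le C\int_0^{\ell_k}\frac{dr}{\mu(r)},$$
and \eqref{scales} gives $u\in L^1_tC^\mu$. In the H\"older case,
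$$\|u(t)\|_{C^\alpha}\le C\,(\ell_{k+1}5^{-s})^{-\epsilon}(\ell_k5^{-s})^{1-\alpha}\le C .$$

\smallskip\noindent\emph{Step 3: The solution.}
We discard $h_{k,b}$ at the time $t_{k,b}$. That is, we let
$$p(t)=S_{k+1}f_0-\sum_{b:\ t_{k,b}<t}h_{k,b}\quad(t\in I_k),\qquad p(t)=S_1f_0\quad(t\ge t_1).$$
This step function jumps only at the midpoints, and $\|p(t)\|_*\le C\|f_0\|_*$.

Let $\gamma=\epsilon/(4C_0)$ and $Y=L^2\cap C^\gamma$. Away from the midpoints $\Phi_t$ is a measure preserving diffeomorphism, and we define $R_t$ as in Section 2. For $t\in I_k$,
$$\|R_t\|_{Y\to Y}\le C5^{2\gamma C_0s(t)}=C5^{\epsilon s(t)/2}=:a(t),\qquad\|p(t)\|_Y\le C\ell_{k+1}^{-\gamma}\|f_0\|_* ,$$
by \eqref{hbounds}. For $t\ge t_1$ we take $a(t)=C$. Since $|dt|=\epsilon(\log5)\,d_k5^{-\epsilon s}|ds|$, we have $\int_{I_k}a\le Cd_k$. It follows that $a\in L^1(0,T)$ and
$$\int_0^Ta(t)\|p(t)\|_Y\,dt\le C\Big(1+\sum_k\ell_{k+1}^{\epsilon-\gamma}\Big)\|f_0\|_*\le C\|f_0\|_* .$$
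Picard iteration, with the integrals taken in $L^2$, now solves
$$q(t)=\int_0^tR_\tau\big(p(\tau)+q(\tau)\big)d\tau$$
with $q\in C([0,T];L^2)$ and $\|q(t)\|_Y\le C\|f_0\|_*$. Away from the midpoints define
$$f(t)=(p(t)+q(t))\circ\Phi_t^{-1}.$$
It is linear in $f_0$ and satisfies the required bound.

\smallskip\noindent\emph{Step 4: Verification of the equation.}
For $\phi\in C_c^\infty$ we have $\la f(t),\phi\ra=\la p(t)+q(t),\phi\circ\Phi_t\ra$. Between consecutive midpoints, and after the last one, this function is absolutely continuous with derivative $\la f,u\cdot\nabla\phi+R^*\phi\ra$. This derivative is integrable on $(0,T)$.

As $t\to t_{k,b}$ from either side, $\phi\circ\Phi_t\to\phi\circ\pi_{k,b}$ in $L^2$. The jump of $\la f(t),\phi\ra$ at $t_{k,b}$ is thus $-\la h_{k,b},\phi\circ\pi_{k,b}\ra$, which vanishes by \eqref{invisible}. As $t\to0$, we have $q(t)\to0$ and $\phi\circ\Phi_t\to\phi$ in $L^2$, and $\la h_{k,b},\phi\ra=O(\ell_k)$ by \eqref{hbounds}. Hence $\la f(t),\phi\ra\to\la f_0,\phi\ra$. So $f$ extends to a weakly continuous function which solves \eqref{lin} on $[0,T]$. \qed

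\subsection{Proof of Lemma \ref{snake}}
We follow the scheme of \cite{ACM}. We need to control the cross-sections of the snake and not only its shape, so we give the construction.

\smallskip\noindent\emph{Step 1: Three model ribbons.}
Let $Q=[0,1]\times[-\frac12,\frac12]$. A \emph{ribbon} is a smooth embedding $\beta:[0,1]\times[-2\kappa,2\kappa]\to Q$ with Jacobian $1$, which maps the ends $\{x=0\}$ and $\{x=1\}$ into $\partial Q$ and all other points into the interior, and whose core $\beta(\cdot,0)$ cuts $Q$ into two parts of equal area.

We fix three model ribbons, which exit through the right, top and bottom sides respectively. Each is the identity near $x=0$. Near $x=1$, each has the form $e+(x-1)\mathbf n+y\,\mathbf n^\perp$, where $e$ is the midpoint of the exit side and $\mathbf n$ is the outer normal. The first model is the identity. For the other two, take a smooth embedded arc $c(x)$ with the required end behavior which bisects the area. Let $\mathbf N$ be its left normal and $k$ its curvature, and put
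$$\beta(x,y)=c(x)+\zeta\,\mathbf N(x),\qquad |c'(x)|\big(\zeta-\tfrac12k(x)\zeta^2\big)=y,$$
where $\zeta$ is the root near $0$. This is a ribbon if $\kappa$ is small.

\smallskip\noindent\emph{Step 2: Refinement.}
Divide $Q$ into $25$ equal squares. For an exit on the right or at the bottom, order them respectively by
$$\begin{matrix}3&4&5&6&7\\2&11&10&9&8\\1&12&13&14&25\\18&17&16&15&24\\19&20&21&22&23\end{matrix}
\qquad\qquad\text{or}\qquad\qquad
\begin{matrix}9&10&11&12&13\\8&7&22&21&14\\1&6&23&20&15\\2&5&24&19&16\\3&4&25&18&17\end{matrix}$$
For an exit at the top, reflect the second table. The $j$th square has an entry side and a different exit side. These determine a model $\beta_j$ and an orientation preserving similarity $T_j$ from $Q$ onto that square. The \emph{refinement} of the model $\beta$ is
$$\tilde\beta(x,y)=T_j\beta_j(25x-j+1,y),\qquad\frac{j-1}{25}\le x\le\frac j{25}.$$
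The pieces join smoothly and have Jacobian $1$. The core bisects each small square, and hence bisects $Q$. So $\tilde\beta$ is a ribbon.

\smallskip\noindent\emph{Step 3: Moving $\beta$ to $\tilde\beta$.}
Around the entry and exit midpoints, use coordinates $(p,q)$ normal and tangent to the side. Consider the field $(\partial_qH,-\partial_pH)$ with $H=(\log5)\,pq\,\theta$, where $\theta$ is a radial cut-off equal to $1$ up to radius $\frac18$ and supported in radius less than $\frac14$. This field is tangent to the side, and it is the same whichever of the two adjacent squares is used to define it. Let $\Psi_1$ be the time-one map of these two fields. It preserves $Q$, and it equals $(5p,q/5)$ near the ends of the ribbon. Hence $\Psi_1\circ\beta$ is a ribbon which agrees with $\tilde\beta$ near both ends.

Two proper arcs in a disc which agree near their ends are ambient isotopic relative to the boundary. Together with the uniqueness of tubular neighborhoods, this gives a diffeomorphism $\Psi_2$ of $Q$, equal to the identity near $\partial Q$, with $\Psi_2\circ\Psi_1\circ\beta=\tilde\beta$ for $|y|\le\frac32\kappa$. The function $\det\nabla\Psi_2-1$ is compactly supported in the two open discs which form $\operatorname{int}Q\setminus\Psi_1\beta(\Sigma)$. It has integral zero on each, because each disc and its image have area $\frac12-\kappa$. By Moser's theorem \cite{Mo} we may modify $\Psi_2$ on compact subsets of these discs so that it preserves area.

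By Smale's theorem \cite{Sm}, $\Psi_2$ is joined to the identity by a smooth path of diffeomorphisms equal to the identity near $\partial Q$. Moser's argument with a parameter makes this path area preserving without changing its endpoints. Thus $\Psi_2$ is the time-one map of a smooth divergence-free field compactly supported inside $Q$, and $\Psi_2\circ\Psi_1\circ\beta=\tilde\beta$ on $\Sigma$.

\smallskip\noindent\emph{Step 4: Iteration.}
Let $\beta^{(0)}$ be the identity, and obtain $\beta^{(i+1)}$ by refining every piece of $\beta^{(i)}$. Then $\beta^{(i)}$ passes once through each of the $25^i$ subsquares of $Q$ of side $5^{-i}$, as a rescaled model.

For $s\in[i,i+\frac12]$, let $v$ be the rescaled field generating $\Psi_1$, placed once at each entry or exit midpoint of $\beta^{(i)}$. For $s\in[i+\frac12,i+1]$, let $v$ be the rescaled field generating the appropriate $\Psi_2$ in each subsquare. Reparametrize time so that $v$ vanishes near the ends of these intervals. Only finitely many model fields occur, and at each time the copies have disjoint supports, so \eqref{vbounds} holds. The support of $v$ lies within distance $\frac14$ of $Q$, so $v$ can be extended periodically.

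The flow at time $i$ equals $\beta^{(i)}$ on $\Sigma$. It therefore maps each vertical segment into a square of side $5^{-i}$. It converges uniformly by \eqref{vbounds}, and the lemma follows. \qed

\section{Perturbations of the 2d Euler equations}

We now prove Theorem \ref{nonlin}. The velocity is log-Lipschitz, but it depends on the data, so Theorem \ref{main} does not apply directly. We show instead that a bound on the vorticity determines the dynamics of suitable data to leading order, and that these dynamics violate the bound.

\subsection{Proof of Theorem \ref{nonlin}}
For an integer $M\ge2$ let $p=2-1/M$. Let $E_M$ be the set of $\omega_0\in\mathcal Y$ which have a weak solution on $[0,1/M]$ with
\begin{equation}\label{apriori}
\|\omega(t)\|_{L^p}\le M,\qquad\|\omega(t)\|_{L^\infty}\le M .
\end{equation}
Every datum with a Yudovich solution lies in some $E_M$.

Each $E_M$ is closed. Indeed, solutions satisfying \eqref{apriori} are equicontinuous in time as distributions, so a subsequence converges weakly in $L^p\cap L^4$ at every time. The Biot--Savart kernel $k(y)=y^\perp/(2\pi|y|^2)$ lies in $L^{p'}+L^{4/3}$. Hence the velocities converge pointwise and boundedly, and the limit is a solution. By Baire's theorem, it remains to show that $E_M$ has empty interior.

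Fix $\bar\omega\in C_c^\infty(\{|x|<1\})$ and $\epsilon>0$. Consider the data
\begin{equation}\label{data}
\omega_0^N(x)=\bar\omega(x)+\eta_N(|x|)\,h(x/|x|),
\end{equation}
where $h\in C^\infty(\mathbb S^1)$, $|h|\le\epsilon$, and $\eta_N\in C_c^\infty((0,1))$ takes values in $[0,1]$ and equals $1$ on $[e^{-N},\frac12]$. It suffices to choose $h$ so that $\omega_0^N\notin E_M$ for large $N$. Let
$$\Gamma(y)=\nabla k(y)=\frac1{2\pi|y|^4}\begin{pmatrix}2y_1y_2&y_2^2-y_1^2\\y_2^2-y_1^2&-2y_1y_2\end{pmatrix},$$
and for $A\in SL_2(\R)$ let
$$\mathcal G(A)=\int_{\mathbb S^1}\Gamma(A\theta)h(\theta)\,d\theta,\qquad\mathcal K(A)=\int_{\mathbb S^1}K(-A\theta)h(\theta)\,d\theta .$$
The deformation $A$ and the gain of vorticity $b$, at time $\tau/N$ and radius $e^{-N\sigma}$, will be described by
\begin{equation}\label{model}
\partial_\tau A=\Big(\int_0^\sigma\mathcal G(A(\tau,\sigma'))\,d\sigma'\Big)A,\qquad
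\partial_\tau b=\int_0^\sigma\mathcal K(A(\tau,\sigma'))\,d\sigma',
\end{equation}
with $A=\mathrm{Id}$ and $b=0$ at $\tau=0$.

\begin{lemm}\label{limit}
Let $(A,b)$ be a continuous solution of \eqref{model} on $[0,\Lambda]\times[0,1]$, with $A$ in $SL_2(\R)$. If $\omega_0^N\in E_M$ for infinitely many $N$, then $|b(\Lambda,1)|\le2M$.
\end{lemm}

Given the lemma, we only need an $h$ for which \eqref{model} has a global solution with $|b(\tau,1)|\to\infty$.

\smallskip\noindent\emph{Case 1: $K$ is not a linear combination of the entries of $\Gamma$.}
Project $\theta\mapsto K(-\theta)$ onto the orthogonal complement of these entries in $L^2(\mathbb S^1)$, and let $h$ be a small positive multiple of the result. Then $\mathcal G(\mathrm{Id})=0$ and $\mathcal K(\mathrm{Id})>0$. So $A=\mathrm{Id}$, $b=\tau\sigma\,\mathcal K(\mathrm{Id})$ is the required solution.

\smallskip\noindent\emph{Case 2: $K$ is such a combination.}
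After a rotation of coordinates, $K=c\,\Gamma_{11}$ with $c\ne0$. Take $h=\epsilon\,\theta_1\theta_2$ and $A=\operatorname{diag}(e^a,e^{-a})$. By parity, $\mathcal G(A)=\varphi(a)\operatorname{diag}(1,-1)$ and $\mathcal K(A)=c\,\varphi(a)$, where
$$\varphi(a)=\frac\epsilon\pi\int_{\mathbb S^1}\frac{\theta_1^2\theta_2^2\,d\theta}{(e^{2a}\theta_1^2+e^{-2a}\theta_2^2)^2}=\frac\epsilon{4\cosh^2a}.$$
The system becomes $b=ca$ and $\partial_\tau a=\int_0^\sigma\varphi(a)\,d\sigma'$. It has a global solution because $\varphi$ is bounded and Lipschitz. The function $a$ is non-negative and non-decreasing in both variables. If $a(\tau,1)\le a_*$ for all $\tau$, then $\partial_\tau a(\tau,1)\ge\varphi(a_*)>0$ for all $\tau$, which is absurd. Hence $|b(\tau,1)|\to\infty$. \qed

\subsection{Proof of Lemma \ref{limit}}
Let $\omega$ be a solution with data \eqref{data} satisfying \eqref{apriori}, and let $0\le t\le\Lambda/N$ with $N\ge\Lambda M$. Constants below may depend on $M,\Lambda,R,\bar\omega,h$, but not on $N$. The velocity is bounded and log-Lipschitz, so \eqref{duhamel} holds. We work in the frame which moves with the particle starting at $0$. In this frame the velocity is $v(x)=k*\omega(x)-k*\omega(0)$, and its flow $\Phi_t$ fixes $0$.

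\smallskip\noindent\emph{Step 1: The contribution of larger scales.}
Put
$$L(t,r)=\int_{|y|>r}\Gamma(y)\,\omega(t,y)\,dy,\qquad F(t,r)=\int_{|y|>r}K(-y)\,\omega(t,y)\,dy .$$
By \eqref{apriori}, both are $O(1+|\log r|)$ and are uniformly Lipschitz in $\log r$. For each fixed $D\ge1$ we have
\begin{equation}\label{key}
v(t,x)=L(t,|x|)\,x+O(|x|),\qquad\int_{|x|<Dr}|R\omega(t,x)-F(t,r)|\,dx\le C_Dr^2 .
\end{equation}
For the first estimate, split the Biot--Savart integral at $|y|=2|x|$. The inner part is $O(|x|)$, and in the outer part $k(x-y)-k(-y)=\Gamma(y)x+O(|x|^2|y|^{-3})$. For the second, split $\omega$ at $|y|=2Dr$. Use the $L^2$ bound for $R$ on the inner part, and $|K(x-y)-K(-y)|\le C|x||y|^{-3}$ on the outer part.

\smallskip\noindent\emph{Step 2: The flow and the vorticity on each annulus.}
Let $e^{-N-1}\le|x|\le1$. By \eqref{key}, $g(t)=\log|\Phi_t(x)|$ satisfies $|g'|\le C(1+|g|)$. Thus $|g(t)-g(0)|\le(N+2)(e^{C\Lambda/N}-1)=O(1)$, which means that
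\begin{equation}\label{dist}
D^{-1}|x|\le|\Phi_t(x)|\le D|x|
\end{equation}
for some $D$ independent of $N$. Consequently $\dot\Phi_t(x)=L(t,|x|)\Phi_t(x)+O(|x|)$. Define
$$\partial_t\tilde A(t,r)=L(t,r)\tilde A(t,r),\quad\tilde A(0,r)=\mathrm{Id},\qquad\tilde b(t,r)=\int_0^tF(s,r)\,ds .$$
The matrix $L$ is trace-free, and $\int_0^t|L(s,r)|\,ds=O(1)$ for $e^{-N-1}\le r\le1$. So $\tilde A$ stays in a fixed compact subset of $SL_2(\R)$. Gronwall's lemma gives
\begin{equation}\label{flowapp}
\Phi_t(x)=\tilde A(t,|x|)\,x+O(|x|/N).
\end{equation}
Since $\Phi_t$ preserves measure, \eqref{duhamel}, \eqref{key} and \eqref{dist} also give, for $e^{-N}\le r\le1$,
\begin{equation}\label{vortapp}
\int_{r/2<|x|<r}\big|\omega(t,\Phi_t(x))-\omega_0^N(x)-\tilde b(t,|x|)\big|\,dx=O(r^2/N).
\end{equation}
On this annulus $\tilde b(t,|x|)=\tilde b(t,r)+O(1/N)$. Hence \eqref{apriori} implies
\begin{equation}\label{bbound}
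|\tilde b(t,r)|\le2M+O(1/N).
\end{equation}

\smallskip\noindent\emph{Step 3: Closing the system.}
Let $e^{-N}\le r\le1$. The homeomorphism $\Phi_t$ fixes $0$ and satisfies \eqref{dist}. So the sets $\{|y|>r\}$ and $\Phi_t(\{r<|x|<1\})$ differ only within $\{r/D\le|y|\le Dr\}\cup\{|y|\ge1/D\}$, and this region contributes $O(1)$ to $L$. Therefore
\begin{align*}
L(t,r)&=\int_{r<|x|<1}\Gamma(\Phi_t(x))\,\omega(t,\Phi_t(x))\,dx+O(1)\\
&=\int_{r<|x|<1}\Gamma\big(\tilde A(t,|x|)x\big)\big(\omega_0^N(x)+\tilde b(t,|x|)\big)dx+O(1).
\end{align*}
In the second line we used \eqref{flowapp} and \eqref{vortapp}, which give an error $O(1/N)$ on each of $O(N)$ dyadic annuli.

For $A\in SL_2(\R)$, the map $\theta\mapsto A\theta/|A\theta|$ of the circle has Jacobian $|A\theta|^{-2}$. Hence $\int_{\mathbb S^1}\Gamma(A\theta)\,d\theta=\int_{\mathbb S^1}\Gamma=0$, and the radial terms $\tilde b$ and $\bar\omega(0)$ contribute nothing. The term $\bar\omega-\bar\omega(0)$ and the region $|x|>\frac12$ contribute $O(1)$. The same argument applies to the kernel $K(-y)$. We conclude that
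$$L(t,r)=\int_r^1\mathcal G(\tilde A(t,\rho))\frac{d\rho}\rho+O(1),\qquad
F(t,r)=\int_r^1\mathcal K(\tilde A(t,\rho))\frac{d\rho}\rho+O(1).$$
Thus $(A_N,b_N)(\tau,\sigma)=(\tilde A,\tilde b)(\tau/N,e^{-N\sigma})$ satisfies \eqref{model} up to errors $O(1/N)$, uniformly on $[0,\Lambda]\times[0,1]$. The maps $\mathcal G$ and $\mathcal K$ are Lipschitz on compact subsets of $SL_2(\R)$. Gronwall's lemma, in the supremum norm in $\sigma$, gives $(A_N,b_N)=(A,b)+O(1/N)$. The lemma now follows from \eqref{bbound}. \qed

\section{Conclusion}

For divergence-free fields in $L^1_tC^\mu$, the Osgood condition is necessary and sufficient for a non-scalar singular integral forcing always to destroy the $L^\infty$ existence theory. The same loss occurs for all fields in $L^1_t(BV\cap L^\infty)$, and for the 2d Euler equations with any non-scalar forcing. We have left one point open. For a general non-Osgood modulus, the $C^\mu$ norm of the field in Theorem \ref{sharp} is integrable in time, and we have made it bounded only for H\"older moduli. We do not know whether it can be made bounded for every non-Osgood $\mu$.

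\end{document}
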